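\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}
\renewcommand{\thethmintro}{\Alph{thmintro}}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\del}{\partial}
\newcommand{\delbar}{\bar{\partial}}
\newcommand{\orb}[1]{\langle #1\rangle}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\mult}{mult}

\title{On the Zigzags of Compact Complex Manifolds}
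\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The double complex of forms on a compact complex manifold is a direct sum of squares and zigzags. We determine, in every dimension, which zigzags occur and all linear relations and congruences between their multiplicities and the Chern numbers: there are none beyond the known ones. As applications, we show that $n-1$ is the last page on which the Fr\"olicher spectral sequence of an $n$-fold, $n\geq 3$, can have a nonzero differential, that this bound is attained, and we find all linear combinations of multiplicities that are bimeromorphic invariants. In contrast, we prove that connected threefolds satisfy an unexpected polynomial relation.
\end{abstract}

\section*{Introduction}

Let $X$ be a compact complex manifold of dimension $n$ and $\cA_X$ its double complex of $\C$-valued forms. By the structure theorem of \cite{St21} (see also \cite{KQ}), $\cA_X$ splits into squares and zigzags. The dimensions of de Rham, Dolbeault, Bott--Chern and Aeppli cohomology, and of all pages of the Fr\"olicher spectral sequence, can be read off from the finite formal sum
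\[
[\cA_X]:=\sum_{S\text{ zigzag shape}}\mult_S(\cA_X)\cdot S .
\]
This sum cannot be arbitrary. Call a zigzag shape \textbf{$n$-admissible} if
\begin{itemize}
\item it lies in the square $\{0,\dots,n\}^2$,
\item it contains no corner of that square, unless it is a dot, and
\item in case $n=2$, its length is odd.
\end{itemize}
Let $\cM_n$ be the group of integer combinations of $n$-admissible shapes that are invariant under the reflections $(p,q)\mapsto(q,p)$ and $(p,q)\mapsto(n-p,n-q)$. It is shown in \cite[Section 4]{St21} that $[\cA_X]\in\cM_n$. Moreover, the Hirzebruch--Riemann--Roch theorem equates $\chi_p=\sum_q(-1)^qh^{p,q}$ with a combination $td_p$ of Chern numbers. Our main result is the converse. We write $\Omega^U_*$ for the complex bordism ring.

\begin{thmintro}\label{A}
For every $n$, the classes $[\cA_X]$ of compact complex $n$-folds generate $\cM_n$. More precisely, the pairs $([\cA_X],[X])$ generate the group
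\[
\{(v,b)\in\cM_n\times\Omega^U_{2n}\mid \chi_p(v)=td_p(b)\text{ for all }p\}.
\]
\end{thmintro}

Thus every universal linear relation or congruence between cohomological invariants and Chern numbers follows from the restrictions above and the congruences among Chern numbers alone. This answers the linear part of \cite[Question 2.9]{St25}, and its extension to Chern numbers raised in \cite[Section 11]{St22}.

For K\"ahler manifolds, the corresponding statement is due to Kotschick and Schreieder \cite{KS}. The closest earlier work is Stelzig's article \cite{St22}. It proves the statement for Hodge, Betti and Chern numbers in all dimensions. It treats all multiplicities for $n\leq3$, except for the possible relation $d_2^{0,1}=0$ on threefolds, and reduces the general case to infinite sequences of construction problems (see \cite[Problems 2.10 and 2.11]{St25}). The question is still recorded as open in \cite{Ch}. We use the strategy of \cite{KS} and \cite{St22}, which is to find algebraic generators and then realise them. Our contribution is the realisation.

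By Theorem \ref{A}, every $n$-admissible shape occurs on some connected $n$-fold. For shapes of even length this reads as follows.

\begin{corintro}\label{B}
Let $n\geq3$. The Fr\"olicher differential $d_r:E_r^{p,q}\to E_r^{p+r,q-r+1}$ is nonzero on some compact complex $n$-fold if and only if both bidegrees lie in $\{0,\dots,n\}^2$ and neither is a corner. In particular, the largest $r$ for which $d_r\neq0$ is possible is $r=n-1$.
\end{corintro}

This solves \cite[Problem 11.3]{St22}. For comparison, the nilmanifolds with $d_r\neq0$ of Bigalke and Rollenske \cite{BR} have dimension $4r-2$; ours have dimension $r+1$.

\begin{corintro}\label{C}
A linear combination of multiplicities, with coefficients in $\Z$, $\Z/k$ or a field, is a bimeromorphic invariant of compact complex $n$-folds if and only if it agrees on $\cM_n$ with a combination of the multiplicities of the following shapes:
\begin{enumerate}
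\item those meeting the boundary of $\{0,\dots,n\}^2$,
\item those which are not dots and contain $(1,1)$, $(1,n-1)$, $(n-1,1)$ or $(n-1,n-1)$,
\item if $n=4$, those of even length.
\end{enumerate}
\end{corintro}

The invariants in 1.\ and 2.\ were found in \cite{St21}. Completeness was known for $n\leq4$ and field coefficients \cite{St22}.

One may next hope, as in \cite[Question 2.9]{St25}, that connected manifolds of dimension $n\geq3$ satisfy no unexpected \emph{polynomial} relation either. For the Hodge numbers of K\"ahler manifolds this is a theorem of Paulsen and Schreieder \cite{PS}. In general it is false.

\begin{thmintro}\label{D}
Every connected compact complex threefold satisfies
\[
h^{3,0}\,(h^{3,0}-1)\prod_{k=0}^{4}\bigl(b_1-2h^{1,0}_{BC}-k\bigr)=0 .
\]
This polynomial does not vanish identically on $\{v\in\cM_3\mid b_0(v)=1\}$.
\end{thmintro}

We do not decide whether such relations exist for $n\geq4$.

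Almost all our examples are principal elliptic bundles over free quotients of products of curves. On a curve of high genus, many products of one-forms vanish in cohomology. This lets us write down a characteristic class which moves one factor of a monomial at a time, and so produces a zigzag of maximal length with only one fibre direction. Finite group actions then isolate that zigzag. The use of group actions on products of curves is in the spirit of \cite{Sch}.

Section \ref{sec:shapes} lists the generators to be realised, Section \ref{sec:bundles} computes the double complex of an elliptic bundle, and Section \ref{sec:long} contains the constructions. The results above are proved in Section \ref{sec:manifolds}.

\section{Admissible shapes}\label{sec:shapes}

\textbf{Notations and conventions:} Manifolds are compact, and $E:=\C/\Z[i]$. We use the following labels and facts from \cite{St21}.
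\begin{itemize}
\item The shape $S_{1,r}^{p,q}$ has length $2r$ and runs from $(p,q)$ to $(p+r,q-r+1)$. Its multiplicity is the rank of $d_r^{p,q}$. Its mirror image in the diagonal is $S_{2,r}^{q,p}$.
\item The shape $S_d^{p,q}$ has length $2|p+q-d|+1$ and endpoints $(p,d-p)$, $(d-q,q)$. Its multiplicity is $\dim\gr_F^p\gr_{\bar F}^qH^d_{dR}$.
\item A map inducing isomorphisms in $\del$- and $\delbar$-cohomology (an $E_1$-isomorphism) preserves all multiplicities of zigzags.
\end{itemize}
A zigzag other than a dot lives in two total degrees $k$, $k+1$. We call $k$ its \textbf{level}, the components in degree $k$ \textbf{sources} and the others \textbf{sinks}. An $n$-admissible shape has length at most $2n-1$ for $n\geq1$.

Write $\orb{S}_n$, or just $\orb S$, for the sum over the orbit of $S$ under the two reflections. These sums form a basis of $\cM_n$. Let $\cN_n$ be the quotient of $\cM_n$ by the dots. An element of $\cN_n$ is determined by its terms of level at most $n-1$, which we call its \textbf{lower part}.

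Let $x$ and $y$ act on shapes as the shifts by $(1,0)$ and $(0,1)$. By the K\"unneth formula, taking the product with a K\"ahler manifold multiplies $[\cA_X]$ by its Hodge polynomial. The virtual manifolds $\Pro^1$, $E-\Pro^1$ and $\Pro^1\times\Pro^1-\Pro^2$ therefore act as
\[
\alpha=1+xy,\qquad\beta=x+y,\qquad\gamma=xy,
\]
raising the dimension by $1$, $1$ and $2$. This makes $\cM_*$ and $\cN_*$ graded modules over the polynomial ring $\cR=\Z[\alpha,\beta,\gamma]$, and the action preserves lengths. The next lemma is a variant of the algebraic reductions in \cite{KS} and \cite{St22}.

\begin{lem}\label{generators}
The dots in $\cM_*$ form the free module $\cR\cdot1$. The submodule of $\cN_*$ spanned by the shapes of length $\ell$ is generated by the following elements.
\begin{center}
\begin{tabular}{ll}
$\ell=2$: & its elements in $\cN_3$, and $\orb{S_{1,1}^{1,2}}_4$;\\[2pt]
$\ell=3$: & its elements in $\cN_2$ and $\cN_3$;\\[2pt]
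$\ell=2r\geq4$: & $\orb{S_{1,r}^{0,r-1}}_{r+1}$, $\orb{S_{1,r}^{0,r}}_{r+1}$, $\orb{S_{1,r}^{1,r}}_{r+2}$;\\[2pt]
$\ell=2r+1\geq5$: & $\orb{S_r^{0,0}}_{r+1}$, $\orb{S_r^{r,r}}_{r+1}$, $\orb{S_{r+2}^{r+1,r+1}}_{r+2}$.
\end{tabular}
\end{center}
\end{lem}

\begin{proof}
Put $s=x+y$, $t=xy$ and $e=n-r$.

\textbf{Dots.} A combination of dots in $\cM_n$ is determined by its terms of total degree at most $n$, which form a symmetric polynomial. The monomials $\alpha^i\beta^j\gamma^k$ with $i+j+2k=n$ have lowest terms $s^jt^k$. These are a basis of the symmetric polynomials of degree at most $n$.

\textbf{Length $2r+1$.} Duality exchanges the shapes ending in sources with those ending in sinks. So an element of this length is given by its part $F\cdot S_r^{0,0}$, where $F$ is a symmetric polynomial of degree at most $e$ in each variable. Such $F$ are the combinations of the $s^jt^k$ with $j+k\leq e$. Homogenising with a variable $h$, we identify them with the forms of degree $e$ in $\Z[h,s,t]$. Then $\alpha$, $\beta$, $\gamma$ act as $h+t$, $s$, $ht$, and $\Z[h,s,t]=\cR\oplus\cR h$.

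For $r\geq2$, the corner condition says that $s^e$ does not occur. The resulting module is $(\alpha,\gamma)\oplus\cR h$. It is generated by $h$, $t$ and $ht$, which are the three listed orbits. For $r=1$, the monomial $t^e$ is excluded as well. The module is then $(\alpha\beta,\gamma)\oplus\cR h$, with generators in dimensions $2$ and $3$.

\textbf{Length $2r$.} An element of this length is given by its part $F\cdot S_{1,r}^{0,r-1}$. Here $F$ has degree at most $e$ in $x$ and $e+1$ in $y$, and is invariant under $x^ay^b\mapsto x^{e-a}y^{e+1-b}$. Such an $F$ is determined by its terms of degree at most $e$. Let $g_0=1+y$ (for $e=0$) and $g_1=y+xy$ (for $e=1$). Since $1,y$ is a basis of $\Z[x,y]$ over $\Z[s,t]$, a comparison of lowest terms shows that the $F$ form the module $\cR g_0\oplus\cR g_1$.

In $fg_0+f'g_1$, the coefficient of $x^e$ is that of $\beta^e$ in $f$, and the constant term is the coefficient of $\alpha^e$ in $f$. For $r\geq2$, the corner condition says that the first of these vanishes. The generators are then $\alpha g_0-g_1$, $g_1$ and $\gamma g_0$, which are the listed orbits. For $r=1$ both coefficients must vanish, and $n=2$ is excluded. This leaves $(\alpha\beta,\gamma)g_0\oplus(\alpha,\beta,\gamma)g_1$. All its generators lie in dimension $3$, except for $\gamma g_1=\orb{S_{1,1}^{1,2}}_4$.
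\end{proof}

Let $\cV_n\subseteq\cN_n$ be the subgroup generated by the $n$-folds all of whose Chern numbers vanish. Then $\cV_*$ is an $\cR$-submodule, and our goal is to show $\cV_*=\cN_*$.

\section{Elliptic bundles}\label{sec:bundles}

Let $Y$ be a K\"ahler manifold of dimension $m$. Fix $c\in H^2(Y,\Q(i))$ of the form $c=\sigma+\eta$, with $\sigma$ of type $(2,0)$ and $\eta$ of type $(1,1)$. For a bigraded subspace $M\subseteq H^*(Y,\C)$ stable under multiplication by $c$ and $\bar c$, define the double complex
\[
K(M):=\Lambda(\theta,\bar\theta)\otimes M,\qquad d\theta=c,\quad d\bar\theta=\bar c,\quad dM=0,
\]
where $\theta$ has bidegree $(1,0)$ and $\bar\theta$ has bidegree $(0,1)$. With $\Theta=\C\theta\oplus\C\bar\theta$, it is the direct sum of the subcomplexes
\begin{equation}\label{weights}
\theta\bar\theta M^{j-4}\longrightarrow\Theta M^{j-2}\longrightarrow M^j .
\end{equation}

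\begin{prop}\label{model}
There is a complex $(m+1)$-fold $X$ with vanishing Chern numbers and $[\cA_X]=[K(H^*(Y))]$.
\end{prop}

\begin{proof}
After scaling, $c=c'+ic''$ with $c'$ and $c''$ integral. Take a principal $S^1\times S^1$-bundle $\pi:X\to Y$ with these Chern classes, and connection forms $\theta',\theta''$ with harmonic curvatures. Then $\theta=\theta'+i\theta''$ satisfies $d\theta=\sigma+\eta$, where $\sigma,\eta$ now denote harmonic forms. Declaring $\theta$ to be of type $(1,0)$ makes $X$ a holomorphic principal $E$-bundle. The Chern classes of $X$ are pulled back from $Y$, so its Chern numbers vanish.

Put $\Lambda=\Lambda(\theta,\bar\theta)$. This is the Dolbeault cohomology of the fibre, so by Borel's spectral sequence \cite{Bo} the inclusion $N:=\Lambda\otimes\cA_Y\subseteq\cA_X$ is an isomorphism in $\delbar$-cohomology. By conjugation, it is an $E_1$-isomorphism.

Hodge theory gives $\cA_Y=H\oplus P\oplus\del P\oplus\delbar P\oplus\del\delbar P$, where $H$ is the space of harmonic forms and $\del\delbar$ is injective on the bigraded space $P$. Let $\Sigma\subseteq N$ be the subcomplex generated by $\Lambda\otimes P$. Filter $N$ by the degree in $\Lambda$, so that $\theta$ and $\bar\theta$ become closed in the associated graded complex. This shows that $\Sigma$ is a sum of squares and that $N=\Sigma\oplus(\Lambda\otimes H)$ as a bigraded vector space.

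The subcomplex $\Sigma$ contains $\del\cA_Y+\delbar\cA_Y$. For $\psi\in P$, the difference $\del\delbar(\theta\psi)-\theta\,\del\delbar\psi$ is $\pm\sigma\delbar\psi\pm\eta\del\psi$, which lies in $\del\cA_Y+\delbar\cA_Y$. Hence $\Sigma$ contains $\theta\,\del\delbar P$, and likewise $\bar\theta\,\del\delbar P$. Finally, a product of harmonic forms of pure type differs from its harmonic part by an element of $\del\delbar P$. Therefore $N/\Sigma\cong K(H^*(Y))$, and $N\to N/\Sigma$ is an $E_1$-isomorphism.
\end{proof}

\textbf{Products of curves.} Our bases are built from the following data: a set of $m$ \textbf{vertices}, a finite set of \textbf{letters} at each vertex, a finite abelian group $G$, and a character $G\to\mu_4$ for each letter.

\begin{lem}\label{curves}
For each vertex $v$ there is a connected smooth projective curve $C_v$ with a free $G$-action, on which the letters at $v$ are represented by nonzero classes in $H^{1,0}(C_v)\cap H^1(C_v,\Q(i))$. These classes have the prescribed characters, and $a\bar b=0$ for distinct letters $a,b$.
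\end{lem}

\begin{proof}
This is the Godeaux--Serre construction \cite{Se}. If there are $r$ letters, let $\Gamma=G\times\mu_4^r$ act diagonally on $E^r$, with $G$ acting on the coordinate forms by the given characters. Let $\Pro$ be the projective space of two copies of the regular representation of $\Gamma$. The action on $E^r\times\Pro$ is free outside a subset of codimension at least two. Cut a curve out of $(E^r\times\Pro)/\Gamma$ by general hyperplanes and let $C_v$ be its preimage. By the theorems of Bertini and Lefschetz, $C_v$ is smooth and connected and $H^1(E^r)$ injects into $H^1(C_v)$. The action on $C_v$ is free. Take the coordinate forms as the letters. They are orthogonal because $\mu_4^r$ acts trivially on $H^2(C_v)$.
\end{proof}

Let $\omega_v$ be the class of a point on $C_v$. Let $T_v\subseteq H^*(C_v)$ be the subalgebra with basis $1$, $\omega_v$, the letters and their conjugates. All computations below rest on one rule:
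\begin{equation}\label{rule}
\parbox{0.85\textwidth}{The product of two basis elements of $T_v$ of positive degree is zero, unless they are a letter and its conjugate. In that case it lies in $\Q(i)^\times\omega_v$.}
\end{equation}
Put $Y=\prod_vC_v$, $H=H^*(Y)$ and $T=\bigotimes_vT_v\subseteq H$. We will choose a $G$-invariant class $c\in T$ as above and a nontrivial character $\chi:G\to\mu_4$. Denote the eigenspaces by $H_\chi$ and $T_\chi$. The complex $K(H_{\bar\chi})$ is the conjugate of $K(H_\chi)$. Set
\[
k(\chi):=\begin{cases}[K(H_\chi)]&\text{if }\chi=\bar\chi,\\ [K(H_\chi)]+[K(H_{\bar\chi})]&\text{otherwise.}\end{cases}
\]

\begin{lem}\label{isolate}\leavevmode
\begin{enumerate}
\item $k(\chi)\in\cV_{m+1}$, and $k(\chi)$ has no terms of level one.
\item $x[K(H_\chi)]+y[K(H_{\bar\chi})]\in\cV_{m+2}$.
\item For $m\geq2$, the difference $[K(H_\chi)]-[K(T_\chi)]$ is a sum of shapes of length at most $2m-1$. Those of length $2m-1$ are of the form $xS$ or $yS$ with $S$ $m$-admissible. The same holds for the trivial character.
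\end{enumerate}
\end{lem}

\begin{proof}
The class $c$ descends to the quotient of $Y$ by any subgroup of $G$, and these quotients are smooth. Applying Proposition \ref{model} to $Y/\ker\chi$ and $Y/\ker\chi^2$ and subtracting gives $k(\chi)$. A zigzag of level one would have a source in $\Theta H^0_\chi=0$. This proves 1.

For 2., let $G$ act on $E$ so that $H^{1,0}(E)$ has character $\bar\chi$. Apply Proposition \ref{model} to $(Y\times E)/G$ and subtract $\alpha[K(H^*(Y/G))]$.

For 3., write $H^*(C_v)=T_v\oplus I_v$, where $I_v\subseteq H^1(C_v)$ is the orthogonal complement of $T_v^1$. Then $H$ is the direct sum, over all sets $J$ of vertices, of the spaces $\bigotimes_{v\notin J}T_v\otimes\bigotimes_{v\in J}I_v$. Elements of $T_v$ of positive degree annihilate $I_v$. So $c$ acts on such a summand through its restriction to $\prod_{v\notin J}C_v$. By Proposition \ref{model}, the zigzags of this summand are $(m+1-|J|)$-admissible shapes, shifted by monomials of degree $|J|$ in $x,y$. The summand for $J=\emptyset$ is $T$.
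\end{proof}

\section{Long zigzags}\label{sec:long}

\begin{prop}\label{long}
Let $m\geq2$. Up to orbits of shapes strictly shorter than the first one displayed, $\cV_{m+1}$ contains
\begin{enumerate}
\item[(a)] $\orb{S_{1,m}^{0,m}}$,
\item[(b)] $\orb{S_{1,m}^{0,m-1}}$, if $m\geq3$,
\item[(c)] $\orb{S_{m+1}^{m,m}}+\beta v$, for some combination $v\in\cN_m$ of shapes of length $2m-1$,
\item[(d)] $\orb{S_m^{0,0}}$,
\item[(e)] $\orb{S_m^{m,m}}+k\orb{S_m^{0,0}}$ for some $k\in\Z$, if $m\geq3$.
\end{enumerate}
These elements have no terms of level one. In the same sense, $\cV_{m+2}$ contains
\begin{enumerate}
\item[(f)] $\orb{S_{1,m}^{1,m}}$.
\end{enumerate}
\end{prop}

The elements in (a)--(e) will be of the form $k(\chi)$. By Lemma \ref{isolate}, it suffices to study the lower part of $K(T_\chi)$. We write $[\mathsf P]$ for $1$ if the condition $\mathsf P$ holds and $0$ otherwise.

\medskip
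\textbf{Paths.} In the first two constructions, $G$ is a product of copies of $\mu_4$, with tautological characters $\chi_i$. A letter or conjugate letter has \emph{colour} $i$ if its character is $\chi_i^{\pm1}$.

\begin{proof}[Proof of (b)]
Take vertices $1,\dots,m$. For $1\leq i\leq m-1$, put a letter $a_i$ of character $\chi_i$ at the vertex $i$ and a letter $b_{i+1}$ of character $\chi_i^{-1}$ at the vertex $i+1$. Let
\[
c=\sum_{i=1}^{m-1}(\lambda_i\omega_i+a_ib_{i+1}),\qquad\chi=\chi_1\cdots\chi_{m-2},
\]
with $\lambda_i\in\Q(i)^\times$ to be chosen. A monomial in $T_\chi$ contains exactly one factor of each colour $i\leq m-2$, namely $a_i$ or $\bar b_{i+1}$. In colour $m-1$ it contains nothing, $a_{m-1}b_m$, or $\bar a_{m-1}\bar b_m$. Hence $T_\chi$ lives in degrees $m-2$, $m$, $m+2$, and $T_\chi^{m-2}$ has the basis
\[
w_j=a_1\cdots a_{j-1}\,\bar b_{j+1}\cdots\bar b_{m-1},\qquad1\leq j\leq m-1 .
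\]
Put $\hat w_j=\omega_jw_j$ for $j\leq m-1$, and
\[
\hat w_0=0,\qquad\hat w_m=a_{m-1}b_mw_{m-1},\qquad w^*=\bar a_{m-1}\bar b_mw_{m-1}.
\]
The class $\hat w_j$ has type $(j,m-j)$. By \eqref{rule},
\[
cw_j=\lambda_j\hat w_j+\xi_j\hat w_{j+1},\qquad
\bar cw_j=\zeta_j\hat w_{j-1}+\bar\lambda_j\hat w_j+[j=m-1]\,w^*,
\]
with constants $\xi_j,\zeta_j\in\Q(i)^\times$ independent of the $\lambda_i$. Choose $\lambda_1=1$ and, inductively, $\lambda_j\bar\lambda_{j+1}=\xi_j\zeta_{j+1}$. Then the elements
\[
\bar\theta w_{j+1}-\zeta_{j+1}\lambda_j^{-1}\theta w_j,\qquad1\leq j\leq m-2,
\]
have pure type. They are closed, except for the last one, which maps to $w^*$. The remaining sources $\bar\theta w_1,\theta w_1,\dots,\theta w_{m-1}$ and the sinks $\hat w_1,\dots,\hat w_m$ form the zigzag
\[
\bar\theta w_1\to\hat w_1\leftarrow\theta w_1\to\hat w_2\leftarrow\cdots\leftarrow\theta w_{m-1}\to\hat w_m
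\]
of shape $S_{1,m}^{0,m-1}$. So in level $m-1$ we have this shape and one of length two.

By \eqref{weights}, a zigzag of level $m$ has its sources in $\theta\bar\theta T_\chi^{m-2}$. This space occupies only $m-1$ bidegrees, so the length is at most $2m-1$. Adding the conjugate complex gives (b).
\end{proof}

\begin{proof}[Proof of (a) and (f)]
Let $N=m-1$ and take vertices $0,\dots,N$, with letters $a_i,b_{i+1}$ as before for $0\leq i\leq N-1$. Let $J$ consist of $N$ and the odd numbers between $1$ and $N$. At each vertex $j\in J$ put a further letter $f_j$ of character $\chi_0$. Let
\[
c=\sum_{i=0}^{N-1}a_ib_{i+1}+\sum_{j\in J}\bar f_ja_0+\sum_{j\text{ odd}}f_j\bar a_0,\qquad\chi=\chi_0\cdots\chi_{N-1}.
\]
A monomial in $T_\chi$ has an odd number of factors of each of the $N$ colours. As there are only $N+1$ vertices, it has exactly one of each. So $T_\chi$ lives in degrees $N$ and $N+2$, and $T_\chi^N$ has the basis
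\begin{align*}
w_j&=a_0a_1\cdots a_{j-1}\,\bar b_{j+1}\cdots\bar b_N&&(0\leq j\leq N),\\
w_j'&=f_ja_1\cdots a_{j-1}\,\bar b_{j+1}\cdots\bar b_N&&(j\in J),
\end{align*}
where $w_0=\bar b_1\cdots\bar b_N$. The classes $\hat w_j=\omega_jw_j$ and $\hat w_j'=\omega_0w_j'$ have type $(j+1,m-j)$ and form a basis of $T_\chi^{N+2}$. Put $\hat w_{-1}=\hat w_{N+1}=0$. Omitting nonzero coefficients, \eqref{rule} gives
\begin{align*}
cw_j&=\hat w_{j+1}+[j\text{ odd}]\,\hat w_j',&cw_j'&=\hat w_j,\\
\bar cw_j&=\hat w_{j-1}+[j\in J]\,\hat w_j',&\bar cw_j'&=[j\text{ odd}]\,\hat w_j .
\end{align*}
The lower part of $K(T_\chi)$ is that of $\Theta T_\chi^N\to T_\chi^{N+2}$. This complex contains the zigzag
\[
\hat w_0\leftarrow\bar\theta w_1\to\hat w_1'\leftarrow\theta w_1\to\hat w_2\leftarrow\bar\theta w_3\to\hat w_3'\leftarrow\cdots,
\]
which ends with $\hat w_N'\leftarrow\theta w_N$ if $N$ is odd and with $\hat w_N\leftarrow\theta w_N'$ if $N$ is even. Its shape is $S_{2,m}^{m,0}$. The remaining basis elements span a complementary subcomplex. It has no sink of type $(1,m)$, so its zigzags have at most $m-1$ sinks and length at most $2m-1$. This proves (a).

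Part 2 of Lemma \ref{isolate}, applied to $\bar\chi$, now gives an element with lower part $xS_{1,m}^{0,m}+yS_{2,m}^{m,0}$, up to shorter shapes. This is (f).
\end{proof}

\textbf{Stars.} In the next three constructions we use vertices $0,1,\dots,N$ and $G=\{\pm1\}^N$, with tautological characters $\chi_i$. For $1\leq i\leq N$, put a letter $z_i$ at the vertex $0$ and a letter $a_i$ at the vertex $i$, both of character $\chi_i$. Let
\[
\ell_i=a_i+\bar a_i,\qquad c_0=\sum_{i=1}^Nz_i\ell_i,\qquad\chi=\chi_1\cdots\chi_N .
\]
The lowest degree of $T_\chi$ is $N$, and $T_\chi^N=U\oplus\bigoplus_iU_i$, where
\[
U=\bigotimes_{j=1}^N\langle a_j,\bar a_j\rangle,\qquad
U_i=\langle z_i,\bar z_i\rangle\otimes U^{(i)},\qquad
U^{(i)}=\bigotimes_{j\neq i}\langle a_j,\bar a_j\rangle .
\]
We use two observations. The elements of $U$ annihilated by all $\ell_i$ are the multiples of $\ell:=\ell_1\cdots\ell_N$. The quotient $Q:=U/\sum_i\ell_iU^{(i)}$ is one-dimensional, and every monomial has nonzero image in it.

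\begin{proof}[Proof of (c)]
Take $N=m-1$ and $c=c_0$. The lower part of $K(T_\chi)$ is that of the sum of the three complexes
\[
\theta U\to\bigoplus_iz_i\omega_iU^{(i)},\qquad
\bar\theta U\to\bigoplus_i\bar z_i\omega_iU^{(i)},\qquad
\bigoplus_i\Theta U_i\to\omega_0U .
\]
In such a two-step complex, the kernel counts the odd zigzags ending in sources, and the cokernel counts those ending in sinks (dots included in both cases).

The first complex has kernel $\C\theta\ell$, and $\theta\ell$ has nonzero components in all $N+1$ source bidegrees. So it contains the shape $xS_N^{0,0}$. The two extreme source bidegrees are one-dimensional, so every other zigzag has at most $N-1$ sources and is shorter. In the same way, the second complex gives $yS_N^{0,0}$ and shorter shapes.

The third complex has cokernel $Q$, so one zigzag passes through all $N+1$ sink bidegrees. Its shape is $S_{m+1}^{m,m}$. Every other zigzag has at most $N-1$ sinks and is shorter.

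Together with Lemma \ref{isolate}, this shows that all further terms of length $2m-1$ belong to orbits $\orb{xS}$, with $S$ $m$-admissible of that length. Such an $S$ is symmetric in the diagonal, so $\orb{xS}_{m+1}=\beta\orb S_m$.
\end{proof}

The only orbits of the maximal length $2m+1$ in dimension $m+1$ are $\orb{S_m^{0,0}}$ and $\orb{S_m^{m,m}}$. Their multiplicities are $\dim H_{dR}^m/(F^1+\bar F^1)$ and $\dim(F^m\cap\bar F^m)H_{dR}^m$. For (d) and (e), only these two numbers have to be considered.

\begin{proof}[Proof of (d)]
Take $N=m-1$, add a letter $z$ of character $\chi_1$ at the vertex $0$, and let
\[
c=c_0+z\bar a_1+\bar za_1 .
\]
We enlarge $U_1$ by $\langle z,\bar z\rangle\otimes U^{(1)}$. No differential of $K(T_\chi)$ ends in degree $m$, so $S_m^{m,m}$ does not occur. Moreover, $H^m_{dR}$ is the direct sum of the kernels of $d$ on $\Theta U$ and on $\bigoplus_i\Theta U_i$, compatibly with both filtrations.

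For $u,u'\in U$, compare the factors at the vertex $0$ in $cu+\bar cu'$. This shows that $\theta u+\bar\theta u'$ is closed if and only if $\ell_iu=\ell_iu'=0$ for all $i$ and $u+u'=0$. So the first kernel is spanned by $(\theta-\bar\theta)\ell$. This element has nonzero components of types $(m,0)$ and $(0,m)$, and contributes one copy of $S_m^{0,0}$.

The second kernel contains the elements
\[
\bar\theta\,\bar z_i\prod_{j\neq i}\bar a_j\quad(1\leq i\leq N),\qquad(\bar\theta-\theta)\,\bar z\prod_{j\neq1}\bar a_j .
\]
They lie in $\bar F^1$, and their $(0,m)$-components span the $(0,m)$-part of $\bigoplus_i\Theta U_i$. Hence the second kernel lies in $F^1+\bar F^1$ and contributes nothing.
\end{proof}

\begin{proof}[Proof of (e)]
Take $N=m-2\geq1$. Add a letter $z$ at the vertex $0$ and one more vertex with a single letter $b$, both letters being $G$-invariant. Let
\[
c=c_0+\omega_0+\omega_1+\dots+\omega_N+zb .
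\]
We still have $T_\chi^{m-2}=U\oplus\bigoplus_iU_i$. For $u\in U$ and $u'\in U^{(i)}$, we find
\[
c\,z_iu'=\omega_iz_iu',\qquad
c\,\bar z_iu'=\omega_i\bar z_iu'+\kappa_i\,\omega_0\ell_iu',\qquad
cu\in(\omega_0+zb)u+\sum_i\omega_iU_i,
\]
with $\kappa_i\neq0$, together with the conjugate formulas. So $cT_\chi^{m-2}+\bar cT_\chi^{m-2}$ is the sum of the spaces
\[
\omega_iU_i,\qquad\omega_0\ell_iU^{(i)},\qquad(\omega_0+zb)U,\qquad(\omega_0+\bar z\bar b)U .
\]
Modulo this sum, $\omega_0U$, $zbU$ and $\bar z\bar bU$ all have the same image, which is a copy of $Q$. Thus $\Omega=zb\,a_1\cdots a_N$ and $\bar\Omega$ define proportional nonzero classes in $H^m_{dR}(K(T_\chi))$, and $S_m^{m,m}$ occurs.

Each copy of $S_m^{m,m}$ contributes one dimension to the image of $\del$ in bidegree $(m,0)$. This image lies in $T_\chi^{m,0}=\C\Omega$, so the multiplicity is one.
\end{proof}

\begin{rem}
In (e), the elliptic bundle over $Y/\ker\chi$ itself contains $S_m^{m,m}$ exactly once, as asked for in \cite[Problem 2.10]{St25}. Indeed, $T^G$ has no class of type $(m,0)$ unless $N=1$. For $N=1$, the only candidate is $z_1a_1b$. The coefficient of $z_1a_1b$ minus that of $z_1\bar a_1b$ is a functional which is nonzero on this class, but vanishes on $cT^1+\bar cT^1$ and on $T^{0,3}$.
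\end{rem}

One more example takes care of the shapes of length two.

\begin{lem}\label{short}
The orbits $\orb{S_{1,1}^{0,2}}_3$, $\orb{S_{1,1}^{1,1}}_3$ and $\orb{S_{1,1}^{1,2}}_4$ lie in $\cV_*$.
\end{lem}

\begin{proof}
Take $G=\mu_4$ with its tautological character $\chi$. Put letters $g,h$ at the vertex $0$ and $f$ at the vertex $1$, such that $\bar f$, $\bar g$, $h$ have character $\chi$. Let $c=g\bar f+\varepsilon hf$ with $\varepsilon\in\{0,1\}$. Since $c$ restricts to zero on both curves, $K(H_\chi)$ and $K(T_\chi)$ differ only by dots. Up to nonzero coefficients,
\[
c\bar f=\varepsilon h\omega_1,\quad\bar c\bar f=\bar g\omega_1,\quad c\bar g=\omega_0\bar f,\quad\bar ch=\varepsilon\omega_0\bar f,\quad\bar c\bar g=ch=0 .
\]
So the lower part of $K(H_\chi)$ is $S_{1,1}^{0,2}+S_{2,1}^{1,1}+\varepsilon S_{1,1}^{1,1}$, and
\[
k(\chi)=\orb{S_{1,1}^{0,2}}+(1+\varepsilon)\orb{S_{1,1}^{1,1}}.
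\]
The two values of $\varepsilon$ give the first two claims. For $\varepsilon=1$, part 2 of Lemma \ref{isolate} gives $2\orb{S_{1,1}^{1,2}}+\orb{S_{1,1}^{2,1}}\in\cV_4$. Now subtract $\beta\orb{S_{1,1}^{1,1}}_3=\orb{S_{1,1}^{1,2}}+\orb{S_{1,1}^{2,1}}$.
\end{proof}

\section{Complex manifolds}\label{sec:manifolds}

\textbf{Low dimensions.} The threefold missing from \cite{St22} is obtained by changing the complex structure on Nakamura's parallelisable solvmanifold \cite{Na}.

\begin{lem}\label{nakamura}
There is a complex threefold with vanishing Chern numbers on which $d_2:E_2^{0,1}\to E_2^{2,0}$ has rank one.
\end{lem}

\begin{proof}
Choose $\lambda>0$ with $e^\lambda+e^{-\lambda}=3$ and a lattice $L\subseteq\R^2$ preserved by $\operatorname{diag}(e^{-\lambda},e^\lambda)$. Let $X$ be the quotient of $\C\times\C^2$ by the translations in $2\pi i\Z\times(L+iL)$ and by
\[
(z,w_1,w_2)\mapsto(z+\lambda,e^{-\lambda}w_1,e^\lambda w_2).
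\]
The forms $\mu_1=e^zdw_1$, $\mu_2=e^{-z}dw_2$ and $\nu=e^zd\bar w_1$ descend to $X$. We declare
\[
dz,\qquad\varphi:=\mu_1-\mu_2,\qquad\nu
\]
to be a basis of the $(1,0)$-forms. Then $\mu_1=e^{z-\bar z}\bar\nu$ has type $(0,1)$. The equations
\[
d\nu=dz\wedge\nu,\qquad d\varphi=dz\wedge(2\mu_1-\varphi)
\]
show that this structure is integrable. The tangent bundle is smoothly trivial, and the level sets of $z$ are complex tori.

Suppose $u\,dz+v\varphi+w\nu$ is holomorphic. Then $\delbar v=\delbar w=0$ and $\delbar u=2v\mu_1$. On the tori, $\mu_1$ is a nonzero constant $(0,1)$-form and hence not $\delbar$-exact. So $v=0$, and the holomorphic one-forms are spanned by $dz$ and $\nu$. Thus the image of $d_1$ in $E_1^{2,0}$ is spanned by $dz\wedge\nu$.

A $d$-exact holomorphic two-form vanishes on the tori. It is therefore a combination of the holomorphic forms $dz\wedge\nu$ and $dz\wedge\varphi$, necessarily with constant coefficients. Both are exact, since $dz\wedge\varphi=d(\mu_1+\mu_2)$. Hence $d_1$ and $d_2$ together kill a two-dimensional subspace of $E_1^{2,0}$, and $d_2^{0,1}$ has rank one.
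\end{proof}

\begin{prop}\label{low}
$\cV_n=\cN_n$ for $n\leq3$.
\end{prop}

\begin{proof}
We have $\cN_0=\cN_1=0$. The group $\cN_2$ is generated by $\orb{S_1^{0,0}}$. This is realised by a Hopf surface, that is, by Proposition \ref{model} with $Y=\Pro^1$ and $c\neq0$.

For $n=3$ there are six orbits of level two and six of level one. Those of level two are represented by
\[
S_{1,1}^{0,2},\quad S_{1,1}^{1,1},\quad S_2^{1,0},\quad S_3^{2,2},\quad S_{1,2}^{0,2},\quad S_2^{0,0}.
\]
The first two are given by Lemma \ref{short}, and $\orb{S_2^{1,0}}=\beta\orb{S_1^{0,0}}$. The other three follow in turn from parts (c), (a) and (d) of Proposition \ref{long} with $m=2$, since the error terms there have level two.

It remains to realise the orbits of level one modulo those of level two. Take $Y=E^2$ with coordinate forms $a,b$. The terms of level one in $K(H^*(Y))$ come from $\Theta\to H^2(Y)$, and each of the following classes gives exactly one orbit:
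\[
\begin{array}{c|ccccc}
c&ab&a\bar b&ab+a\bar b&ia\bar a&ab+ia\bar a\\\hline
\text{orbit of}&S_{1,1}^{1,0}&S_{1,1}^{0,1}&S_2^{2,1}&S_1^{0,0}&S_2^{2,2}
\end{array}
\]
The sixth orbit $\orb{S_{1,2}^{0,1}}$ has multiplicity one in the threefold of Lemma \ref{nakamura}.
\end{proof}

\textbf{Linear relations.}

\begin{proof}[Proof of Theorem \ref{A}]
We show by induction on $\ell$ that all orbits of length $\ell\geq2$, in all dimensions, lie in $\cV_*$. It suffices to treat the generators in Lemma \ref{generators}, and we may work modulo shorter shapes. Proposition \ref{low} and Lemma \ref{short} cover $\ell\leq3$ and all generators of dimension at most three.

For $\ell=2r\geq4$, the remaining generators are given by parts (b), (a) and (f) of Proposition \ref{long} with $m=r$. For $\ell=2r+1\geq5$, parts (d) and (e) with $m=r$ give the two generators of dimension $r+1$ when $r\geq3$. These two span all elements of length $\ell$ in $\cN_{r+1}$. So part (c) with $m=r+1$ gives the third generator.

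Thus $\cV_*=\cN_*$. As the dots form $\cR\cdot1$, the first assertion follows.

For the second we argue as in \cite{KS} and \cite{St22}. Let $(v,b)$ satisfy $\chi_p(v)=td_p(b)$ for all $p$. By Milnor's results (see \cite{Sto}), $\Omega^U_*$ is generated by projective manifolds and is detected by Chern numbers. So we may assume $b=0$. Since $\cV_n=\cN_n$, we may further assume that $v=f(\alpha,\beta,\gamma)$ consists of dots. Write $f=f_0(\alpha,\gamma)+(\alpha+\beta)g$. The vanishing of all $\chi_p(v)$ means that $v$ vanishes at $y=-1$, that is, $f_0(1-x,-x)=0$. The polynomials $(1-x)^ix^k$ with $i+2k=n$ are linearly independent, so $f_0=0$. As $\alpha+\beta=[\cA_E]$, the element $v$ is realised by products with $E$, and these are null-bordant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
The condition on the two bidegrees says precisely that $S_{1,r}^{p,q}$ is $n$-admissible. By Theorem \ref{A}, it then has nonzero multiplicity on some $n$-fold. The condition forces $r\leq n-1$, and it holds for $r=n-1$ and $(p,q)=(0,n-1)$.
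\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
By the blow-up formula \cite{StBl}, blowing up a submanifold $Z$ of codimension $r\geq2$ adds
\[
\sum_{i=1}^{r-1}(xy)^i[\cA_Z]=xy\,[\cA_{Z\times\Pro^{r-2}}]
\]
to $[\cA_X]$. By weak factorisation \cite{AKMW}, all differences of bimeromorphic $n$-folds therefore lie in $xy\,\cM_{n-2}$. Conversely, $xy\,[\cA_Z]$ is the difference of the classes of the bimeromorphic manifolds $Z\times\Pro^1\times\Pro^1$ and $Z\times\Pro^2$. By Theorem \ref{A}, such differences generate all of $xy\,\cM_{n-2}$.

So the invariants are the homomorphisms on $\cM_n$ that vanish on the orbits $\orb{xyS}$ with $S$ $(n-2)$-admissible. The $n$-admissible shapes not of the form $xyS$ are exactly those listed.
\end{proof}

\textbf{A polynomial relation.} Closed holomorphic one-forms and their conjugates inject into $H^1_{dR}$ with complementary images inside $F^1+\bar F^1$. Hence
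\[
\delta(X):=b_1(X)-2h^{1,0}_{BC}(X)
\]
is the multiplicity of $S_1^{0,0}$. In particular, it is a non-negative bimeromorphic invariant.

\begin{proof}[Proof of Theorem \ref{D}]
We must show that $h^{3,0}(X)\geq2$ implies $\delta(X)\leq4$. The hypothesis implies that $X$ has positive Kodaira dimension. By Iitaka's fibration theorem \cite[\S\S5--6]{Ue}, after replacing $X$ by a bimeromorphic manifold there is a holomorphic surjection $f:X\to Z$ with connected fibres, where $Z$ is a projective manifold of positive dimension and the very general fibre $F$ has Kodaira dimension zero. So $F$ is a point, an elliptic curve or a surface of Kodaira dimension zero. By the Enriques--Kodaira classification \cite{BHPV}, $b_1(F)\leq4$.

We claim that the kernel of $H^1(X,\C)\to H^1(F,\C)$ is $f^*H^1(Z,\C)$. Choose a divisor $D\subseteq Z$ such that $f$ is a submersion over $Z^\circ=Z\setminus D$, and put $X^\circ=f^{-1}(Z^\circ)$. Let $u:\pi_1(X)\to\C$ be a homomorphism vanishing on $\pi_1(F)$. By the homotopy sequence, its restriction to $\pi_1(X^\circ)$ descends to some $u':\pi_1(Z^\circ)\to\C$.

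Let $D_i$ be a component of $D$. Choose a small disc in $X$ which meets $f^{-1}(D)$ only in its centre, with the centre lying over a general point of $D_i$. The boundary of the disc is contractible in $X$ and maps to a positive multiple of a meridian of $D_i$. So $u'$ vanishes on all meridians and factors through $\pi_1(Z)$. As $\pi_1(X^\circ)\to\pi_1(X)$ is surjective, the claim follows.

Consequently $b_1(X)\leq b_1(Z)+4$. On the other hand, $2h^{1,0}_{BC}(X)\geq2h^{1,0}(Z)=b_1(Z)$. This gives $\delta(X)\leq4$.

Finally, $b_0$, $h^{3,0}$ and $\delta$ are the coefficients of three different basis elements of $\cM_3$: the orbits of the dots at $(0,0)$ and $(3,0)$, and $\orb{S_1^{0,0}}$. So they take arbitrary values independently on $\cM_3$.
\end{proof}

\end{document}
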